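\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Spectra of interacting matrix fields]{Convergence of the empirical spectral distribution of interacting matrix fields: subcritical equations and three-dimensional Yang--Mills}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of nonlinear heat equations for $N\times N$ Hermitian matrices, driven by a Gaussian matrix field so rough that the nonlinearity must be renormalized. For subcritical polynomial nonlinearities, under a variance and a parity condition, we prove that the renormalized solution exists up to a time independent of $N$. It is bounded in operator norm, uniformly in $N$ and in the regularization. As $N\to\infty$, its spectral distributions and its spectra converge to those of the solution driven by semicircular noise, and the renormalized planar expansion of this limit converges. The result covers the Langevin dynamic of $U(N)$ Yang--Mills theory on the three-dimensional torus, and gives the 't~Hooft limit of its regularized Wilson loops for short times.
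\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge0$, and set $\T^d=(\R/2\pi\mathbb Z)^d$ and $D=d+2$. Points of $\R\times\T^d$ are written $z=(t,x)$. We write $\|\cdot\|$ for the operator norm and $\tr=N^{-1}\Tr$. Let $W$ be a finite family of independent $N\times N$ Hermitian white noises on $\R\times\T^d$, each normalized so that $W(h)$ is a GUE matrix with $\E\tr W(h)^2=\|h\|_{L^2}^2$. Given a matrix $K$ of real kernels, we form the Gaussian matrix field
\[
\Psi_\eps=K*\varrho_\eps*(\one_IW),\qquad \varrho_\eps(t,x)=\eps^{-D}\varrho(t/\eps^2,x/\eps).
\]
Here $\varrho$ is smooth, radial in $x$, supported in $[0,1]\times\{|x|\le1\}$, and has integral one. The noise acts during $I=[0,t_1]$, where $t_1\in(0,\infty]$. Finite values of $t_1$ are needed only for Wilson loops.

A \emph{monomial} is the product of a word and of normalized traces of words. A \emph{trace polynomial} is a linear combination of monomials. Let $F(\Phi)$ be a tuple of trace polynomials in the components of a field $\Phi$ and their spatial derivatives, which is Hermitian when $\Phi$ is. Let $G$ be the heat kernel and $A=A^{(N)}$ a deterministic tuple of Hermitian matrices. Our object is the solution $\Phi=\Phi^{(N)}_\eps$ of
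\begin{equation}\label{eq}
\Phi=A+\Psi_\eps+G*\big(\one_{t>0}F(\Phi)+\one_I\,C_\eps(\Phi)\big),
\end{equation}
where $C_\eps$ is a counterterm. If $K=\sqrt2\,G$, this is a nonlinear heat equation with regularized white noise. We want to know the behaviour of the eigenvalues of $\Phi$ as $\eps\to0$ and $N\to\infty$.

Without interaction the question is well understood. Rogers and Shi \cite{RS} treated Brownian entries, and Pardo, P\'erez and P\'erez-Abreu \cite{PPP} fractional Brownian entries with Hurst index $H>1/2$. Jaramillo, Pardo and P\'erez \cite{JPP} then showed that roughness is no obstacle: for a large class of covariances, the spectral measures of $A$ plus a symmetric Gaussian matrix process converge to a time change of the solution of Burgers' equation. Fluctuations are studied in \cite{DJP}, and \cite{SYY} is a survey. With interaction and Brownian noise, the limit is a free diffusion; see \cite{BS,GS}.

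Much less is known when interaction and roughness occur together. Deya and Schott \cite{DS} constructed integrals of polynomials of the non-commutative fractional Brownian motion for $H>1/4$, and Deya \cite{De} proved convergence of the corresponding matrix integrals for $H\ge1/2$. The closest work is that of Chandra, Hairer and Peev \cite{CHP}. They solve singular equations with $q$-Gaussian noise locally in time, including the free $\Phi^4_3$ equation, in a Banach algebra with a norm stronger than the operator norm. Their results concern the limiting equations, not their matrix approximations. For fixed $N$, equation \eqref{eq} falls under the theory of \cite{Ha,CH,BCCH}, but the bounds of that theory, and with them the time of existence, depend on $N$.

The main example is gauge theory, whose limit $N\to\infty$ was proposed by 't~Hooft \cite{tH1}. This limit is known in the plane \cite{Le} and on the lattice at strong coupling \cite{Ch,SZZ}. The Langevin dynamic in three dimensions was constructed for a fixed group by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}. Large $N$ limits of singular equations have been obtained for vector models \cite{SSZZ}, where the limit is of mean-field type. We are not aware of such a result for a continuum gauge theory in three dimensions.

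The obstacle is that the unknown is inserted \emph{between} copies of the noise. If $\Gamma_i,\Gamma_i'$ are independent large GUE matrices and $X$ is a fixed contraction, then $\sum_{i\le k}\Gamma_iX\Gamma_i'$ has norm $O(\sqrt k)$. If $X$ is chosen after seeing the matrices, the norm can be of order $k$. Hence the cancellations behind renormalization do not hold for all inserted matrices at once. We prove that they hold for every smooth \emph{adapted} insertion, at every order of the expansion, and that this suffices.

Put $B_m=[0,4^{-m}]\times\{|x|\le2^{-m}\}$. For a multi-index $\alpha$, let $|\alpha|$ be its length, with time derivatives counted twice. Our assumptions are the following.
\begin{itemize}
\item[\textbf{(H1)}] For some $a\in(0,D/2)$ we have $K=\sum_{m\ge0}K_m$, where $K_m$ is smooth, even in $x$, zero for $t\le0$, supported in $B_m$ if $m\ge1$, and
\[
|\partial^\alpha K_m|\le C_\alpha\,2^{m(D/2+a+|\alpha|)}\quad\text{for all $\alpha$, on bounded time intervals.}
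\]
\item[\textbf{(H2)}] Assign the dimension $la+i$ to a monomial with $l$ factors and $i$ derivatives. Every monomial of $F$ has dimension less than $\min(a+2,D/2)$. Moreover, either $F$ is \emph{odd}, meaning that $l+i$ is always odd, or all dimensions are less than $2$.
\end{itemize}
Thus $\Psi_\eps$ has regularity almost $-a$, uniformly in $\eps$. The bound by $a+2$ is subcriticality. The bound by $D/2$ keeps variances finite, and follows from subcriticality for white noise in $d\ge3$. The last condition allows constant counterterms despite the sharp start at time zero.

Suppose that $A^{(N)}$ converges in non-commutative distribution to a tuple $\mathsf a$. Let $(\mathcal A,\tau)$ be the $C^*$-algebra with faithful trace generated by $\mathsf a$ and a semicircular white noise $\mathsf s$ free from it. Our counterterms will be polynomials in $N^{-2}$. The \emph{free equation} is \eqref{eq} with $W,A,\tr,N^{-2}$ replaced by $\mathsf s,\mathsf a,\tau,0$. A \emph{test function} is a real, smooth, compactly supported function which vanishes for $t\le0$.

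\begin{Theorem}\label{main}
Assume \textbf{(H1)} and \textbf{(H2)}, that $\sup_N\|A^{(N)}\|<\infty$, and that $A^{(N)}$ converges in distribution to $\mathsf a$. There exist $T,\delta>0$ and counterterms $C_\eps$, all independent of $t_1$, with the following properties. Each $C_\eps$ is a tuple of trace polynomials in $\Phi,\nabla\Phi$, whose coefficients are polynomials in $N^{-2}$. Suprema below are over $[0,T]\times\T^d$.
\begin{enumerate}
\item[(i)] For each test function $\varphi$ there is $C_\varphi$ such that, for all $N$ and all $0<\eps'\le\eps\le1$, with probability at least $1-2e^{-N}$ the solutions $\Phi^{(N)}_\eps,\Phi^{(N)}_{\eps'}$ exist on $[0,T]$ and
\[
\sup\|\varphi*\Phi^{(N)}_\eps\|\le C_\varphi,\qquad \sup\|\varphi*(\Phi^{(N)}_\eps-\Phi^{(N)}_{\eps'})\|\le C_\varphi\,\eps^\delta .
\]
\item[(ii)] The free equation has a solution $\Phi^{(\infty)}_\eps$ on $[0,T]$. As $\eps\to0$, the field $\varphi*\Phi^{(\infty)}_\eps$ converges uniformly in norm to a limit, denoted $\varphi*\Phi^{(\infty)}$.
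\item[(iii)] Let $\eps_N\to0$ at any rate. Let $Y^{(N)}(z)$ be a fixed self-adjoint polynomial in the components of finitely many fields $\varphi_i*\Phi^{(N)}_{\eps_N}(z)$, and define $Y^{(\infty)}(z)$ likewise. The empirical spectral measure of $Y^{(N)}(z)$ converges weakly to the distribution of $Y^{(\infty)}(z)$, in probability and uniformly in $z$. If $A^{(N)}$ converges strongly, the spectra converge in the same sense for the Hausdorff distance.
\item[(iv)] If $F$ is replaced by $\zeta F$, then $\varphi*\Phi^{(\infty)}$ extends holomorphically to $|\zeta|<2$.
\end{enumerate}
On compact subsets of $(t_1,T]\times\T^d$, statements (i)--(iii) hold for the fields themselves, without test functions.
\end{Theorem}

By the free Wick formula, the Taylor coefficients in $\zeta$ of the moments of $\Phi^{(\infty)}$ are sums of renormalized planar diagrams. So (iv) says that the planar expansion converges, and (iii) identifies its sum with the matrix limit. For convergence of planar series in another setting, see \cite{tH2}.

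For $d=0$ and $K(t)=t_+^{H-1/2}$, the noise is a matrix fractional Brownian motion of Riemann--Liouville type, and negative indices $H=-a/2$ are allowed. For $d=4$ and $F=-\Phi^3$, every $a<1$ is allowed, although the number of divergent diagrams tends to infinity as $a\uparrow1$. For $d=3$ and white noise we obtain the following.

\begin{Corollary}\label{ym}
Let $d=3$, $K=\sqrt2\,G$, $A=0$ and $g,\mathfrak m\in\R$. There are polynomials $c_\eps$ such that Theorem \ref{main} (i)--(iii) holds for the $U(N)$ Yang--Mills Langevin dynamic in DeTurck gauge,
\begin{align*}
\partial_t\Phi_i=\Delta\Phi_i&+\sum_j\Big(\mathrm ig[\Phi_j,2\partial_j\Phi_i-\partial_i\Phi_j]-g^2[\Phi_j,[\Phi_j,\Phi_i]]\Big)\\
&+\one_I\big(c_\eps(N^{-2})+\mathfrak m\big)(\Phi_i-\tr\Phi_i)+\sqrt2\,\varrho_\eps*(\one_IW_i).
\end{align*}
If $t_1<t\le T$ and $U^{(N)}$ is the holonomy of $\mathrm ig\Phi^{(N)}_{\eps_N}(t)$ along a smooth loop, then $\tr U^{(N)}\to\tau(U^{(\infty)})$ in probability.
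\end{Corollary}

Here $g^2$ is the 't~Hooft coupling. After time $t_1+\eps^2$ the equation is the deterministic Yang--Mills heat flow, so $\tr U^{(N)}$ is a regularized Wilson loop of the kind used in \cite{CC,CCHS}. Two limitations should be stated. The result is local in time and does not construct an invariant measure. Also, \cite{CCHS} singles out one finite mass by gauge covariance. We allow every fixed $\mathfrak m$, but do not determine how that particular value depends on $N$.

The organization of the proof by scales, with truncated effective forces, is taken from Kupiainen \cite{Ku} and Duch \cite{Du}. Conditioning on a slightly earlier time is familiar from stochastic sewing \cite{L,Ge}. The first half of Lemma \ref{hyper} is a matrix version of the norm bound for free Wigner integrals in \cite{BS}, and a reduction to commutative moment estimates also appears in \cite{CHP}. The new ingredients are Lemma \ref{hyper} as a way to pass from variances to operator norms, and the bound on adapted insertions in Proposition \ref{force}.

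Section \ref{s2} contains the estimate on matrix Wiener chaos. Section \ref{s3} constructs the counterterms and bounds the effective forces. Section \ref{s4} derives uniform bounds on the solution, and Section \ref{s5} passes to the limit.

\section{Preliminaries on matrix Wiener chaos}\label{s2}

For a random matrix or scalar $U$, put $\|U\|_{(p)}=(\E\|U\|^{pN})^{1/pN}$. Let $\Gamma$ be a GUE matrix with $\E\tr\Gamma^2=1$. Gaussian concentration and the bound $\E\|\Gamma\|\le C$ (see \cite{AGZ}) give $\sup_N\|\Gamma\|_{(p)}<\infty$ for every $p$.

A monomial is \emph{multilinear} if each variable occurs in it exactly once. For such a monomial $w$ in $k+l$ variables, a square-integrable kernel $f$, and deterministic matrices $X=(X_1,\dots,X_l)$, let
\[
I_k(w,f;X)=\int f(z_1,\dots,z_k)\,w\big(W(dz_1),\dots,W(dz_k),X_1,\dots,X_l\big).
\]
This is an entrywise multiple Wiener--It\^o integral, and the variable $z_i$ includes the index of the noise.

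\begin{Definition}
A planar family of complexity $c$ is a sequence
\[
U_N(X)=\sum_{g,k\le c}\ \sum_w N^{-2g}I_k(w,f_{g,k,w};X),\qquad N\ge1,
\]
where $l\le c$ and the kernels do not depend on $N$.
\end{Definition}

For deterministic matrices $x,y$ we have
\[
\E[\Gamma x\Gamma]=\tr x,\qquad \E\tr(\Gamma x\Gamma y)=\tr x\,\tr y,\qquad \E[\Gamma\tr(\Gamma x)]=N^{-2}x .
\]
By Wick's formula, a multilinear monomial in $W(h_1),\dots,W(h_k),X$ is therefore a planar family, and so are integrals of such monomials. The expectation of a planar family is a trace polynomial in $X$ whose coefficients are polynomials in $N^{-2}$.

\begin{Lemma}\label{hyper}
For all $c$ and $p$ there is $C$ such that every planar family of complexity $c$ satisfies
\[
\sup_N\ \sup_{\|X_i\|\le1}\|U_N(X)\|_{(p)}\le C\sup_N\ \sup_{\|X_i\|\le1}\big(\E\tr U_N(X)^*U_N(X)\big)^{1/2}.
\]
\end{Lemma}

\begin{proof}
First let $U=I_k(w,f;X)$ with $\|X_i\|\le1$. For an integer $s$, the diagram formula gives
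\[
\E\Tr(U^*U)^s=\sum_\pi c_\pi(f)\,m_\pi(X).
\]
The sum runs over the pairings of the $2ks$ noise variables in which no pair lies within one copy of $U$ or $U^*$. The number $c_\pi(f)$ is the corresponding contraction of $2s$ copies of $f$ or $\bar f$. By repeated use of the Cauchy--Schwarz inequality, $|c_\pi(f)|\le\|f\|_{L^2}^{2s}$.

The number $m_\pi(X)$ is a power of $N$ times a product of normalized traces of words in the $X_i$ and $X_i^*$. Hence $|m_\pi(X)|\le m_\pi(1)$. The sum of $m_\pi(1)$ over \emph{all} pairings equals $\E\Tr(V^*V)^s$, where $V=w(\Gamma,\dots,\Gamma,1,\dots,1)$. Since $\|V\|\le\|\Gamma\|^k$,
\[
\E\|U\|^{2s}\le N\,\|f\|_{L^2}^{2s}\,\E\|\Gamma\|^{2ks}.
\]
Taking $s=\lceil p\rceil N$, we obtain
\begin{equation}\label{haag}
\|I_k(w,f;X)\|_{(p)}\le C_{k,p}\|f\|_{L^2}.
\end{equation}

Different chaoses are orthogonal, so in the general case we may fix $k$. Let $\mathcal V$ be the space of sequences $(v_N)_{N\ge1}$ of $(k+l)$-linear maps spanned by the sequences $(N^{-2g}w)_N$ with $g\le c$. It has finite dimension, and we choose a basis among these sequences. The family $U$ is the multiple integral of a $\mathcal V$-valued kernel $f$. We may assume that $f$ is invariant under simultaneous permutations of the $z_i$ and of the first $k$ arguments.

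Fix $N$, matrix units $E_1,\dots,E_k$ and contractions $X_i$. By the It\^o isometry, each entry of $f(\cdot)_N(E_1,\dots,E_k,X)$ has $L^2$ norm at most $C_N(\E\tr U_N(X)^*U_N(X))^{1/2}$. These evaluations separate the points of $\mathcal V$, so finitely many of them span its dual. The coordinates of $f$ in the chosen basis are thus bounded in $L^2$ by the right-hand side of the lemma. Now apply \eqref{haag} to each coordinate.
\end{proof}

\section{Stochastic evolution across scales}\label{s3}

In this section and the next, the Gaussian field is a finite sum
\[
\Psi=\sum_{m\le M}\Psi_m,\qquad \Psi_m=K_m*(\one_IW),
\]
with $K_m$ as in \textbf{(H1)}, except that the support may be $B_{m-1}$. We put $\Psi_m=0$ for $m>M$. The field $\Psi_\eps$ has this form, uniformly in $\eps$. Indeed, choose $M$ with $2^{-M-1}<\eps\le2^{-M}$, and use the kernels $K_m*\varrho_\eps$ for $m<M$ together with $\sum_{m\ge M}K_m*\varrho_\eps$. The last one satisfies the bounds because $\|K_m\|_{L^1}\le C2^{m(a-D/2)}$.

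Constants do not depend on $N$, $M$ or $t_1$ unless we say so. We never use that $F$ is Hermitian.

Write $G=\sum_{m\ge0}G_m$, where $G_m$ is smooth, vanishes for $t\le0$, and satisfies $|\partial^\alpha G_m|\le C_\alpha2^{m(d+|\alpha|)}$. For $m\ge1$ we take it radial in $x$ and supported in $B_m$. Symbols such as $G_{\ge n}$ and $\Psi_{[n,m)}$ denote partial sums.

Choose $\kappa\in(0,a+2]$ and a splitting $F=\sum_{j\ge1}F^j$ such that the monomials of $F^j$ have dimension at most $a+2-j\kappa$. By \textbf{(H2)} we can require $a+2-\kappa<D/2$, and also $a+2-\kappa<2$ if $F$ is not odd. Put
\[
\omega(j,l)=a+2-j\kappa-la .
\]
Then $\omega(j,l)<D/2$ always, and $\omega(j,l)<2$ unless $l=0$ and $F$ is odd. Fix integers $q\ge2/a$ and $J>2(a+4)/\kappa$.

A monomial with $l$ factors and $i$ derivatives is \emph{admissible at order $j$} if $i\le\omega(j,l)$. This forces $j\le J$, $l\le q+1$ and $i\le1$. The counterterm will be a sum $\sum_jC^j$, with $C^j$ admissible at order $j$. We set
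\[
F^j_\infty=\one_{t>0}F^j+\one_IC^j,\qquad F_\infty=\sum_jF^j_\infty .
\]

We use norms which only look at the past. They depend on an integer $k$, which will be increased finitely many times. Let $\mathcal B_n$ be the set of smooth functions $\eta$ supported in $B_n$ with $|\partial^\alpha\eta|\le2^{n(D+|\alpha|)}$ for $|\alpha|\le k$. Define
\[
\|\phi\|_{n,t}=\max_{|\alpha|\le k}2^{-n|\alpha|}\sup_{s\le t,\,x}\|\partial^\alpha\phi(s,x)\|,\qquad
\|f\|^*_{n,t}=\sup_{\eta\in\mathcal B_n}\ \sup_{s\le t,\,x}\|\eta*f(s,x)\| .
\]
For $m\ge n$, a partition of unity splits $\eta\in\mathcal B_n$ into $O(2^{(m-n)D})$ \emph{cells}. Each is $O(2^{-(m-n)D})$ times an element of $\mathcal B_m$, translated by a nonnegative time. Consequently, for $m\ge n\ge1$,
\begin{equation}\label{norms}
\|\phi\|_{m,t}\le\|\phi\|_{n,t},\qquad \|f\|^*_{n,t}\le C\|f\|^*_{m,t},\qquad \|G_n*f\|_{n,t}\le C4^{-n}\|f\|^*_{n,t}.
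\end{equation}

We write $Z_n\preceq2^{n\omega}$ if $\|Z_n\|_{(p)}\le C_{p,\delta}2^{n(\omega+\delta)}$ for all $p$ and all $\delta>0$. This relation is stable under products, by H\"older's inequality. It is also stable under maxima of $O(2^{nD})$ variables, which cost a factor $O(2^{nD/p})$. Each component of $\partial^\alpha\Psi_m(z)$ is a GUE matrix of variance $O(4^{m(a+|\alpha|)})$. On a box of size $2^{-m}$, suprema are bounded by averages of higher derivatives. Hence, on bounded time intervals,
\begin{equation}\label{gauss}
\|\Psi_m\|_{m,t}\preceq2^{ma}.
\end{equation}

The \emph{effective force} at scale $n$ is the formal series $F_n=\sum_{j\ge1}F^j_n$ which solves, order by order in $j$,
\[
F_n(\phi)=F_\infty\big(\phi+\Psi_{\ge n}+G_{\ge n}*F_n(\phi)\big).
\]
Here $\phi$ and $\Psi$ have order zero. Uniqueness of the formal solution gives, for $m\ge n$,
\begin{equation}\label{flow}
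F_n(\phi)=F_m\big(\phi+\Psi_{[n,m)}+G_{[n,m)}*F_n(\phi)\big).
\end{equation}
We have $F^j_n(\phi)=\sum_{l\le qj+1}F_n^{j,l}(\phi,\dots,\phi)$, with $F_n^{j,l}$ symmetric and $l$-linear.

There is $\Lambda\ge1$ such that, for $j\le J$, the value $F_n^j(\phi)(t,x)$ depends only on $\phi$ and $W$ in $[t-\Lambda4^{-n},t]\times\{|y-x|\le\Lambda2^{-n}\}$. We call this set the \emph{range}. We only use scales $n\ge m_0$, where $\Lambda2^{-m_0}\le1/100$.

Where there is no noise, the effective forces are easy to bound. Put $|\phi|_n=\sup\|\phi\|+2^{-n}\sup\|\nabla\phi\|$. For $m\ge n$,
\begin{equation}\label{schauder}
|G_m*f|_n\le C2^{n-m}4^{-n}\sup\|f\|.
\end{equation}
The exponents add up correctly under composition, because
\begin{equation}\label{add}
\omega(j,l)+\omega(j',l')-2=\omega(j+j',l+l'-1).
\end{equation}
Therefore, at any point where $\Psi_{\ge m}$ vanishes throughout the range,
\begin{equation}\label{classical}
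\|F_\infty^{j,l}(\phi_1,\dots,\phi_l)\|+2^{m-n}\|(F_m^{j,l}-F_\infty^{j,l})(\phi_1,\dots,\phi_l)\|\le C_0\,2^{n\omega(j,l)}\prod_i|\phi_i|_n .
\end{equation}
The suprema can be restricted to the range, and $C_0$ depends only on the coefficients of $F_\infty$ there.

\begin{Proposition}\label{force}
The counterterms $C^j$, with coefficients polynomial in $N^{-2}$, and the integer $k$ can be chosen so that the following holds on every bounded time interval. For $j\le J$, $n\ge m_0$ and smooth adapted fields $\phi_1,\dots,\phi_l$, there is a random variable $Z_n\preceq2^{n\omega(j,l)}$ such that, for all $t$ in the interval,
\begin{equation}\label{degree}
\|F_n^{j,l}(\phi_1,\dots,\phi_l)\|^*_{n,t}\le Z_n\prod_i\|\phi_i\|_{n,t}.
\end{equation}
The variable $Z_n$ depends on the fields, but the bounds on its moments do not.
\end{Proposition}

\begin{proof}
We say that a family of maps has \emph{degree} $\omega$ if it satisfies \eqref{degree} with $Z_n\preceq2^{n\omega}$. We argue by induction, for all $N$ at once, ordering the pairs $(j,l)$ by increasing $j$ and then by decreasing $l$. Fix $(j,l)$, and put $\omega=\omega(j,l)$ and
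\[
T_m=F_m^{j,l}-F_{m+1}^{j,l}.
\]
By \eqref{flow}, $T_m$ is a finite sum of earlier maps $F_{m+1}^{j',l'}$ whose arguments are among the $\phi_i$, $\Psi_m$, and $G_m*F_m^{j'',l''}(\cdots)$ with $j''<j$. These arguments are smooth and adapted. So $T_m$ does not involve the counterterm $C^{j,l}$ that we are about to choose, and it has degree $\omega$ by \eqref{norms}, \eqref{gauss} and \eqref{add}.

\smallskip
\emph{Step 1: the counterterm.} Let $\bar T_m$ be the expectation of $T_m$, on deterministic fields, in the model where all the indicators are removed. It is translation invariant. It agrees with $\E T_m$ when $t_1=\infty$ and $t>\Lambda4^{-m}$, so it has degree $\omega$ on deterministic fields.

If $\omega<0$, or if $l=0$ and $F$ is odd, put $L_m=0$. Otherwise $0\le\omega<2$, and we put
\begin{align*}
L_m(\phi_1,\dots,\phi_l)(z)={}&\bar T_m\big(\phi_1(z),\dots,\phi_l(z)\big)(z)\\
&+\one_{\omega\ge1}\sum_i\bar T_m\big(\phi_1(z),\dots,(\cdot-x)\cdot\nabla\phi_i(z),\dots,\phi_l(z)\big)(z).
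\end{align*}
The arguments on the right are constant or linear fields, which make sense on the range. By Section \ref{s2}, $L_m$ is a trace polynomial, admissible at order $j$, with coefficients polynomial in $N^{-2}$ of bounded degree.

On these arguments $\bar T_m$ takes constant or affine values, so its pointwise values are obtained by testing. Thus the first term of $L_m$ is a multilinear map of norm $\preceq2^{m\omega}$, and the second has norm $\preceq2^{m(\omega-1)}$. Define
\[
C^{j,l}=-\sum_{m\ge m_0}L_m .
\]
For fixed $M$ this series converges, by the bound on $F^{j,l}_m-F^{j,l}_\infty$ in \eqref{classical}, which involves only earlier counterterms. The same bound gives $F_n^{j,l}=F_\infty^{j,l}+\sum_{m\ge n}T_m$.

If $F$ is odd, the construction commutes with the map $\phi(t,x)\mapsto-\phi(t,-x)$, which preserves the law of the noise. Hence the counterterms are odd. For $l=0$, the function $\E T_m$ is constant in $x$ and invariant under this map, so it vanishes.

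\smallskip
\emph{Step 2: second moments for deterministic fields.} Let the $\phi_i$ be deterministic, with norms at most one at scale $n$, and let $\eta\in\mathcal B_n$. We claim that $U=\eta*F_n^{j,l}(\phi_1,\dots,\phi_l)(z)$ satisfies
\begin{equation}\label{L2}
(\E\tr U^*U)^{1/2}\preceq2^{n\omega}.
\end{equation}
To estimate the contribution of $T_m$, split $\eta$ into cells at scale $m$. Each cell depends on the noise in a box of size $O(2^{-m})$, so it is independent of all but a bounded number of the others. The fluctuation of $\eta*T_m$ therefore has norm $\preceq2^{m\omega}2^{-(m-n)D/2}$ in the Hilbert space $L^2(\E\tr)$. These bounds are summable over $m\ge n$, since $\omega<D/2$.

It remains to bound the expectation. This is immediate if $\omega<0$, and the expectation vanishes if $l=0$ and $F$ is odd. In the other cases $0\le\omega<2$, and we write
\[
\E F_n^{j,l}=\one_{t>0}F^{j,l}-\one_I\sum_{m<n}L_m+\sum_{m\ge n}\big(\E T_m-\one_IL_m\big).
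\]
The first two terms are pointwise $\preceq2^{n\omega}$. In the $m$-th term of the last sum, cells at negative times contribute nothing, and there are three other kinds of cells.
\begin{itemize}
\item Cells within time $O(4^{-m})$ of $0$ or $t_1$ have total weight $O(4^{-(m-n)})$. They contribute $\preceq2^{m\omega}4^{-(m-n)}$.
\item On the other cells inside $I$ we have $\E T_m=\bar T_m$. Expand the $\phi_i$ by Taylor's formula around the cell. The operator $\bar T_m-L_m$ annihilates the terms of total degree at most $\omega$. In each remaining term, the product of the norms of the arguments at scale $m$, on the range, is $O(2^{-(m-n)(\lfloor\omega\rfloor+1)})$. These cells contribute $\preceq2^{m\omega}2^{-(m-n)(\lfloor\omega\rfloor+1)}$.
\item On the other cells after $t_1$, neither the noise $\Psi_{\ge m}$ nor a counterterm is present. By \eqref{classical} they contribute $O(2^{n-m}2^{n\omega})$.
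\end{itemize}
Each bound sums over $m\ge n$ to $\preceq2^{n\omega}$. This proves \eqref{L2}.

\smallskip
\emph{Step 3: delayed fields.} Let $S_m\psi(t,x)=\psi(t-\Lambda'4^{-m},x)$, where $\Lambda'$ is a large multiple of $\Lambda$. We show that, for adapted $\psi_i$,
\begin{equation}\label{delayed}
\|F_m^{j,l}(S_m\psi_1,\dots,S_m\psi_l)\|^*_{m,t}\le Z_m\prod_i\|\psi_i\|_{m,t},\qquad Z_m\preceq2^{m\omega}.
\end{equation}
Cover space-time by $O(2^{mD})$ boxes of size $2^{-m}$. It suffices to treat one of them, say with initial time $s$. For $z$ in this box and $\eta\in\mathcal B_m$, the quantity $\eta*F_m^{j,l}(\cdots)(z)$ involves only a larger box of comparable size. Using cutoffs and Fourier series on the larger box, we write there
\[
\eta(z-\cdot)=\sum_\nu c_\nu\eta_\nu,\qquad S_m\psi_i=\sum_\nu X_{i,\nu}\varphi_\nu .
\]
The functions $\eta_\nu$ and $\varphi_\nu$ are deterministic, with scalar components, and do not depend on $\eta$, $z$ or $\psi_i$. Their rescaled derivatives grow polynomially in $|\nu|$. Given $L$, after increasing $k$ we have
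\[
|c_\nu|\le C(1+|\nu|)^{-L},\qquad \|X_{i,\nu}\|\le C(1+|\nu|)^{-L}\|\psi_i\|_{m,s}.
\]
Here we chose $\Lambda'$ so that all the times involved are within $\Lambda'4^{-m}/2$ of $s$.

Because of the delay, the matrices $X_{i,\nu}$ depend only on the noise before $s_0=s-\Lambda'4^{-m}/2$. On the other hand,
\[
U_{\boldsymbol\nu}(X)=\int\eta_{\nu_0}\,F_m^{j,l}(X_1\varphi_{\nu_1},\dots,X_l\varphi_{\nu_l})
\]
is a planar family of bounded complexity which depends only on the noise after $s_0$. Condition on the past, and apply Lemma \ref{hyper} and \eqref{L2} with $X_i=X_{i,\nu_i}/\|X_{i,\nu_i}\|$. We find that $\|U_{\boldsymbol\nu}(X)\|\preceq2^{m\omega}$, up to a fixed polynomial factor in $\boldsymbol\nu$. For large $L$ the sum over $\boldsymbol\nu$ converges, which gives \eqref{delayed}.

\smallskip
\emph{Step 4: adapted fields.} Let $m\ge n$. Iterating \eqref{flow}, we express $F_n^{j,l}-F_m^{j,l}$ as a finite sum of compositions of earlier maps at scale $m$, involving $\Psi_{[n,m)}$ and at most $j$ convolutions with $G_{[n,m)}$. By \eqref{norms}, each convolution costs $C4^{-n}=C4^{m-n}4^{-m}$. Together with \eqref{delayed}, this gives
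\begin{equation}\label{lossy}
\|F_n^{j,l}(S_m\psi_1,\dots,S_m\psi_l)\|^*_{n,t}\le4^{(m-n)j}Z_m\prod_i\|\psi_i\|_{m,t},\qquad Z_m\preceq2^{m\omega}.
\end{equation}

We now extrapolate an adapted field from its past. Fix an integer $L>j+D$, and put
\[
\phi^{(m)}=\phi-(1-S_m)^L\phi .
\]
Since $S_{m-1}=S_m^4$, both $\phi^{(m)}$ and $\phi^{(m-1)}$ have the form $S_m\psi$, with $\psi$ adapted and $\|\psi\|_{m,t}\le C\|\phi\|_{n,t}$. The polynomial $(1-S^4)^L-(1-S)^L$ is divisible by $S(1-S)^L$. Hence $\phi^{(m)}-\phi^{(m-1)}=S_m\psi'$, with $\psi'$ adapted and
\[
\|\psi'\|_{m,t}\le C4^{-(m-n)L}\|\phi\|_{n,t},
\]
once $k$ is increased by $2L$ on the right.

For fixed $M$, the map $F_n^{j,l}$ is continuous for the norm $|\cdot|_n$, and $\phi_i^{(m)}\to\phi_i$. So $F_n^{j,l}(\phi_1,\dots,\phi_l)$ equals its value at the fields $\phi_i^{(n)}$, plus the telescoping sum of its increments over $m>n$. Each increment is a sum of $l$ terms of the form \eqref{lossy}, each containing one difference $\phi_i^{(m)}-\phi_i^{(m-1)}$. Thus \eqref{degree} holds with
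\[
C\sum_{m\ge n}4^{(m-n)(j-L)}Z_m\preceq2^{n\omega},
\]
and the induction is complete.
\end{proof}

One may add to $C^j$ any fixed trace polynomial which is admissible at order $j$, and odd if $F$ is. It enters Step 2 in the same way as $F^{j,l}$. Also, if $F$ is Hermitian then so are the counterterms, because $\bar T_m$ maps Hermitian fields to Hermitian fields.

\section{Uniform bounds on the solution}\label{s4}

For fixed $M$ the field $\Psi$ is smooth. The equation $\Phi=A+\Psi+G*F_\infty(\Phi)$ then has a unique maximal solution, which is adapted and continuous in time with values in $C^1(\T^d)$. The next result plays the role of a tightness estimate.

\begin{Proposition}\label{bound}
There is $T>0$, depending only on $F$, on $\sup_N\|A^{(N)}\|$ and on the constants in \textbf{(H1)}, such that with probability at least $1-e^{-N}$ the solution exists on $[0,T]$ and satisfies:
\begin{enumerate}
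\item[(a)] $\sup\|\varphi*(\Phi-\Psi)\|\le C_\varphi$ for every test function $\varphi$;
\item[(b)] $\sup_{t\le T}\|\Phi(t)\|_{C^1}\le R_M$, where $R_M$ may depend on $M$ but not on $N$;
\item[(c)] $\sup_{t_1+s\le t\le T}\|\Phi(t)\|_{C^1}\le C_s$ for every $s>0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\sigma$ be the first time at which $\|\Phi(t)\|_{C^1}$ reaches a large level $R$. Put $f=F_\infty(\Phi)$ on $[0,\sigma]$ and $f=0$ elsewhere. In this proof $F_n$ stands for $\sum_{j\le J}F_n^j$. Define the adapted fields
\[
\phi_n=A+\sum_{m<n}(\Psi_m+G_m*f),\qquad e_n=f-F_n(\phi_n).
\]
Then
\begin{equation}\label{next}
\phi_{n+1}=\phi_n+\Psi_n+\sum_{j\le J}G_n*F_n^j(\phi_n)+G_n*e_n .
\end{equation}

Fix $\delta\in(0,1]$ with $\kappa'=\kappa-(q+1)\delta\ge\kappa/2$, and put $\theta_n=2^{n(a+\delta)}$ and $\lambda_n=2^{-n\kappa'}$. The choice of $J$ gives $4^n\theta_n\lambda_n^J\le2^{-n}$. Apply Proposition \ref{force} at scale $n$ to $\phi_n$, and at scale $n+1$ to all tuples of summands of \eqref{next}. This is a bounded number of tuples for each $n$.

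By Markov's inequality and a union bound, there is a constant $Q$ such that the following holds on an event of probability at least $1-e^{-N}$. For all $n$, all $t\le1$ and all these tuples,
\begin{equation}\label{good}
\|\Psi_n\|_{n,1}\le Q\theta_n,\qquad
\|F_n^{j,l}(\psi_1,\dots,\psi_l)\|^*_{n,t}\le Q\,4^n\theta_n\lambda_n^j\prod_i\frac{\|\psi_i\|_{n,t}}{\theta_n}.
\end{equation}
We used $l\le(q+1)j$. From now on we work on this event.

Since $a>0$, there is a constant $b$ with $\|A+\Psi_{<n}\|_{n,1}\le b\theta_n/2$ for all $n$. Let $n_0$ be large and $T=4^{-n_0}$. We claim that, for $t\le T\wedge\sigma$ and $n\ge n_0$,
\begin{equation}\label{boot}
\|\phi_n\|_{n,t}\le b\,\theta_n,\qquad \|e_n\|^*_{n,t}\le2^{-n/2}.
\end{equation}
Up to time $\sigma$, the bounds \eqref{schauder} and \eqref{classical} give $\|\phi_n\|_{n,t}=O(1)$ and $\sup\|e_n\|=O(2^{-n})$, with constants depending on $M$ and $R$. So only finitely many of the inequalities \eqref{boot} can fail. They hold strictly at $t=0$, and their left-hand sides are continuous in $t$. It is therefore enough to assume \eqref{boot} at a time $t\le T\wedge\sigma$ and to deduce strict inequalities. The constants in this deduction do not depend on $M$, $R$ or $n_0$.

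By \eqref{good} and \eqref{boot},
\begin{equation}\label{fbound}
\|f\|^*_{n,t}\le C4^n\theta_n\lambda_n,\qquad \|G_n*f\|_{n,t}\le C\theta_n\lambda_n\qquad(n\ge n_0).
\end{equation}
For $m<n_0$, only the part of $G_m$ at times at most $T$ contributes to $G_m*f$. That part splits into cells at scale $n_0$ of total weight $O(T)$. Hence $\|G_m*f\|_{n_0,t}\le C\theta_{n_0}\lambda_{n_0}$. Summing over $m$ gives
\[
\|\phi_n\|_{n,t}\le(b/2+Cn_0\lambda_{n_0})\,\theta_n .
\]

Next, $e_n-e_{n+1}=F_{n+1}(\phi_{n+1})-F_n(\phi_n)$. Insert \eqref{next} and expand by multilinearity. By \eqref{flow}, the terms of total order at most $J$ which do not contain $e_n$ cancel $F_n(\phi_n)$. The terms of higher order are bounded by $C4^n\theta_n\lambda_n^{J+1}$. Those containing $G_n*e_n$ are bounded by $C\lambda_n2^{-n/2}$. Since $e_m\to0$ uniformly, \eqref{norms} yields
\[
\|e_n\|^*_{n,t}\le C\sum_{m\ge n}\|e_m-e_{m+1}\|^*_{m+1,t}\le C\lambda_n2^{-n/2}.
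\]
For large $n_0$ both inequalities in \eqref{boot} are strict, which proves the claim. As $\varphi*G$ is smooth and vanishes for $t\le0$, the first bound in \eqref{fbound} gives (a) up to time $T\wedge\sigma$.

To obtain (b) and (c), let $n\ge n_0$. Suppose that after some time $t_0$ we have $\Psi_m=0$ for all $m\ge n$, and that \eqref{classical} holds there with constant $C_0$. By \eqref{boot}, $|\phi_n|_n\le b'\theta_n$ for a constant $b'$. Assume that, for some $m\ge n$, we have $|\phi_m|_n\le2b'\theta_n$ after a time $s_m\ge t_0$. By \eqref{schauder}, \eqref{classical} and \eqref{boot}, after the time $s_{m+1}=s_m+2\Lambda4^{-m}$ we have
\[
|\phi_{m+1}-\phi_m|_n=|G_m*(F_m(\phi_m)+e_m)|_n\le C(C_0)\,2^{n-m}\lambda_n\theta_n .
\]
If $n$ is large in terms of $C_0$, these increments add up to less than $b'\theta_n$. By induction on $m$, we get $|\Phi|_n\le2b'\theta_n$ between the times $t_0+3\Lambda4^{-n}$ and $T\wedge\sigma$.

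Taking $t_0=-\infty$ and $n>M$ large in terms of $M$ gives (b) up to time $T\wedge\sigma$, with $R_M$ independent of $R$. Choosing $R>R_M$ shows that $\sigma>T$. Taking instead $t_0=t_1+4^{1-n}$, the constant $C_0$ involves only $F$, so that $n$ can be chosen in terms of $s$ alone. This gives (c).
\end{proof}

\section{Convergence of the empirical measure of eigenvalues}\label{s5}

We use two known facts. Independent GUE matrices and $A^{(N)}$ converge jointly in distribution, in probability, to a semicircular system and $\mathsf a$, freely independent (Voiculescu \cite{Vo}; see \cite[Theorem 5.4.5]{AGZ}). If $A^{(N)}$ converges strongly, meaning that the norms of polynomials in $A^{(N)}$ also converge, then the joint convergence is strong (Haagerup and Thorbj\o rnsen \cite{HT}, Male \cite{Ma}). Both facts extend at once to trace polynomials.

Since $\tau$ is faithful, the first fact has the following consequence for a trace polynomial $P$ in $A$ and finitely many $W(h_i)$:
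\begin{equation}\label{lsc}
\mathbb P\big(\|P(W,A)\|\le c\big)\to1\quad\Longrightarrow\quad\|P(\mathsf s,\mathsf a)\|\le c .
\end{equation}

The next proposition handles a fixed regularization. We prove it after the theorem.

\begin{Proposition}\label{poly}
Fix $\eps,\gamma>0$, and let $T$ be as in Proposition \ref{bound}. There is a tuple $P_{\eps,\gamma}(z)$ of trace polynomials in $A$ and finitely many $W(h_i)$ such that
\[
\mathbb P\Big(\sup_{t\le T}\|\Phi^{(N)}_\eps(t)-P_{\eps,\gamma}(t)\|_{C^1}\le\gamma\Big)\to1 .
\]
Its coefficients do not depend on $N$, and are continuous in $t$ with values in $C^1(\T^d)$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), we apply Proposition \ref{bound} to a larger system. Replacing factors one at a time, write $F(X)-F(X')=\tilde F(X,X';X-X')$, with $\tilde F$ linear in its last argument. Consider the system for $(X,X',V)$ with initial condition $(A,A,0)$, and with nonlinearity and Gaussian field
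\[
\big(F(X),\,F(X'),\,\tilde F(X,X';V)\big),\qquad \big(\Psi_\eps,\,\Psi_{\eps'},\,\eps^{-\delta}(\Psi_\eps-\Psi_{\eps'})\big).
\]
At scale $m$, the kernels of $\Psi_\eps-\Psi_{\eps'}$ satisfy the bounds of \textbf{(H1)} with an extra factor $C\min(1,2^m\eps)\le C(2^m\eps)^\delta$. So for small $\delta$ the new system satisfies the assumptions of Section \ref{s3}, uniformly in $\eps$ and $\eps'$, with exponents $a+\delta$ and $\kappa-q\delta$ and the same $q,J,m_0$.

The number $\omega(j,l)$ increases by $\delta(qj+1-l)\ge0$. For small $\delta$, its integer part is unchanged for all $j\le J$. Hence the counterterms of the first two components are $C_\eps$ and $C_{\eps'}$.

The subspace $\{X-X'=\eps^\delta V\}$ contains the initial condition and each scale of the noise, and it is preserved by the nonlinearity. By induction along the construction in Proposition \ref{force}, it is preserved by all effective forces and counterterms. The solution of the larger system is therefore
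\[
\big(\Phi_\eps,\ \Phi_{\eps'},\ \eps^{-\delta}(\Phi_\eps-\Phi_{\eps'})\big).
\]
The kernels of the three Gaussian fields are uniformly integrable near the origin, so their convolutions with $\varphi$ are uniformly smooth. As in \eqref{gauss}, the three smeared Gaussian fields are then bounded by a constant with probability at least $1-e^{-N}$. Now Proposition \ref{bound}(a) gives (i), and Proposition \ref{bound}(c) gives its version after $t_1$. We choose $T$ so that all this holds for every $\zeta F$ with $|\zeta|\le2$.

For (ii), fix $\eps$. By \eqref{lsc} and Proposition \ref{poly}, the fields $P_{\eps,\gamma}(\mathsf s,\mathsf a)$ form a Cauchy family as $\gamma\to0$, uniformly in time and in $C^1$. Insert $P_{\eps,\gamma}$ into \eqref{eq}, with $N^{-2}$ replaced by $0$ and $\Psi_\eps$ by a finite-dimensional approximation as in the proof below. At each point the error is a trace polynomial, whose norm is small for large matrices and hence in $\mathcal A$. So the limit $\Phi^{(\infty)}_\eps$ solves the free equation. Applying \eqref{lsc} to the approximants also transfers the bounds of (i) to $\Phi^{(\infty)}_\eps$. This proves (ii).

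For (iii), let $\gamma>0$. By (i), (ii) and Proposition \ref{poly}, there is a trace polynomial $P(z)$, with continuous coefficients, such that
\[
\sup_z\|Y^{(\infty)}(z)-P(z)(\mathsf s,\mathsf a)\|\le\gamma,\qquad
\mathbb P\Big(\sup_z\|Y^{(N)}(z)-P(z)(W,A)\|\le\gamma\Big)\to1 .
\]
We may take $P(z)$ self-adjoint. The two facts recalled above apply to $P(z)$, uniformly in $z$ by compactness. A self-adjoint perturbation of norm $\gamma$ moves the spectral measure by at most $\gamma$ in L\'evy distance, and the spectrum by at most $\gamma$ in Hausdorff distance. Letting $\gamma\to0$ proves (iii). The same arguments apply without test functions after $t_1$.

For (iv), the counterterms of $\zeta F$ are polynomials in $\zeta$. The approximants constructed below are then polynomials in $\zeta$ too, and all our bounds are uniform in $|\zeta|\le2$. So $\varphi*\Phi^{(\infty)}$ is a uniform limit of polynomials on this disc.
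\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
Each component of $\Psi_\eps(z)$ has the form $W(h_z)$, where $z\mapsto h_z$ is smooth with values in $L^2$. Project $h_z$ onto a finite-dimensional subspace, chosen so that the error and finitely many of its derivatives are uniformly small. As in \eqref{gauss}, the resulting field $\sum_i\psi_i(z)W(h_i)$ is as close as we wish to $\Psi_\eps$ in $C^1$, with probability tending to one.

By Proposition \ref{bound}(b), we may assume that $\|\Phi(t)\|_{C^1}\le R$ on $[0,T]$, with $R$ independent of $N$. Divide $[0,T]$ into intervals $[s,s+h]$. On each of them, $\Phi$ is a fixed point of
\[
u\mapsto\Theta+G*\big(\one_{[s,s+h]}F_\infty(u)\big),\qquad \Theta=A+\Psi_\eps+G*\big(\one_{[0,s]}F_\infty(\Phi)\big).
\]
The integral term and its Lipschitz constant are $O(\sqrt h)$ on bounded sets of $C^1$, uniformly in $N$. For small $h$, depending only on $R$ and $\eps$, we thus have $\|\Theta\|_{C^1}\le R+1$, and the map is a contraction of the ball of radius $R+3$. This remains true after small perturbations of $\Theta$ and of the coefficients, and the fixed point depends on them in a Lipschitz way.

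Replace $\Psi_\eps$ by its approximation and $N^{-2}$ by $0$. On each interval in turn, replace the earlier part of $\Phi$ by its approximant, and perform a large fixed number of iterations starting from zero. The result is a trace polynomial of the required kind, and the error is arbitrarily small for large $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ym}]
Here $a=1/2$ and $D=5$. The quadratic and cubic terms are odd, with dimensions $2$ and $3/2$. Take $\kappa=1/2$, give these terms the orders $1$ and $2$, and add the finite mass to the counterterm of order $4$. Then $\omega(j,l)=(5-j-l)/2$.

We check inductively that the counterterms are linear. As long as the earlier ones are linear and of even order, $T_m$ is a polynomial in the noise of degree at most $j+1-l$ and of that parity. So $L_m$ can be nonzero only for
\[
(j,l)=(1,2),\ (2,3),\ (3,2),\ (2,1),\ (4,1).
\]
In the first case $T_m=0$. In the second, $\omega=0$ and $T_m$ is a composition of two quadratic terms, which vanishes on constant fields. In the third, $\omega=0$ and oddness gives $L_m=0$. In the last two cases, oddness excludes derivatives.

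By symmetry under signed permutations of the coordinates, the $i$-th component of the counterterm is a combination of $\Phi_i$ and $\tr\Phi_i$, with coefficients independent of $i$. It is traceless, because $F$ is a sum of commutators. So it has the stated form.

Finally, the holonomy is a norm-convergent series of integrals of products of the matrices $\Phi_i(t,x)$. On bounded sets it depends continuously on the field in the uniform norm. The last assertion therefore follows from the uniform approximation by trace polynomials after $t_1$.
\end{proof}

\end{document}
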